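\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\newcommand{\ang}{\nabla\mkern-13mu/\,}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Semilinear wave equations on the Schwarzschild manifold:\\ Global Decay Estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the defocusing wave equation with power $\frac32\le p\le5$ outside a Schwarzschild black hole. Away from the horizon, every solution of finite energy is shown to obey the global Strichartz estimates of large time exponent. No symmetry, smallness or weighted decay is assumed. The constant is polynomial in the energy, and away from the photon sphere it is independent of the energy.
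\end{abstract}

\section{Introduction}

A wave outside a black hole loses energy through the horizon and to infinity, but it can linger near the sphere of closed light rays. A local decay estimate says that even a large defocusing wave eventually leaves each bounded region. It does not prevent the wave from concentrating again and again, on smaller scales or further out. Our objective is to count these concentrations, and so to pass from local decay to decay in global, unweighted norms.

The exterior Schwarzschild manifold is $\R\times(2M,\infty)\times S^2$ with
\begin{equation}
g=-\mu\,dt^2+\mu^{-1}dr^2+r^2d\omega^2,\qquad \mu=1-\frac{2M}{r}.
\end{equation}
We study
\begin{equation}\label{nlw}
\Box_g\phi=f(\phi),
\end{equation}
where the model case is $f(u)=|u|^{p-1}u$. The conserved energy is denoted by $E$.

Blue and Soffer \cite{BS1} stated an integrated local decay estimate for $p=3$, using a multiplier of Morawetz type \cite{Mo}. Their commutator argument was corrected in \cite{BS2}, and related nonlinear estimates appear in \cite{BS3,BSt}. For linear waves, decay rates were obtained in \cite{BSt,DR} and global Strichartz estimates in \cite{MMTT}.

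The strongest large data results for (\ref{nlw}) that we know of are those of Mei, Wei and Yang. They prove integrated local energy decay for $p_0<p<5$, with $p_0\approx1.52$ \cite{MWY1}. For $\frac{1+\sqrt{17}}2<p<5$ and smooth compactly supported data, they also prove global space-time bounds and sharp pointwise decay \cite{MWY1,MWY2}. Those global results rest on $r$-weighted energies, so they do not apply to general data of finite energy, which is the setting of \cite{BS1}.

For the quintic equation in flat space, scale invariant norms are bounded in terms of the energy \cite{Na}. The explicit bounds of \cite{Tao,Do} grow exponentially in a power of $E$. See \cite{DL} for asymptotically flat metrics under an additional a-priori assumption.

In this paper we prove that there is an absolute $q_0<\infty$ such that, for $\frac32\le p\le5$, $r_0>2M$ and every solution of finite energy,
\begin{equation}\label{intro}
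\|\phi\|_{L^q_tL^s(\R\times\{r\ge r_0\})}\le C\,E^{1/2}(1+E)^{76/q},\qquad q\ge q_0,\quad \frac1q+\frac3s=\frac12 .
\end{equation}
The factor $(1+E)^{76/q}$ can be dropped if a neighbourhood of $r=3M$ is removed. We also show that $\|\phi(t)\|_{L^6(r\ge r_0)}\to0$. The full statement is theorem \ref{main}. For $p<5$ the estimate is not perturbative even when $E$ is small, because the effective coupling at length scale $R$ grows like $R^{(5-p)/2}$. For $p=5$ it bounds a critical norm by a polynomial in the energy, in the presence of trapping.

The proof uses several older ideas. Induction on energy goes back to Bourgain \cite{Bo}, and Morawetz estimates centred at a space-time point to Nakanishi \cite{Na}. Lorentz transformations were used to remove momentum by Kenig and Merle \cite{KM}. Here the induction lowers the local energy by a fixed \emph{proportion} at each step, changing frame as it goes, and it never compares $\phi$ with a linear wave. Linear theory enters only at the photon sphere.

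Section \ref{sP} fixes notation and defines concentration cubes. In section \ref{sM} we prove the local decay estimate in the form we need, and in section \ref{sC} a Morawetz estimate about a point. Section \ref{sF} shows how a change of frame lowers the local energy. Section \ref{sI} counts concentration cubes in a small region, and section \ref{sT} treats the photon sphere. Section \ref{sG} assembles the global estimate.

\section{Preliminaries}\label{sP}

In this section we describe the solutions considered and the objects to be counted.

We choose units with $M=1$. The tortoise co-ordinate $x$ satisfies $dr/dx=\mu$ and vanishes at $r=3$. We put $y=r\omega\in\R^3$, $z=(t,y)$ and $dm=r^2dx\,d\omega$, and we write $|\ang\phi|=r^{-1}|\nabla_\omega\phi|$. Norms $L^s$ refer to $dy$ unless stated otherwise. The Minkowski metric is $\eta$. Lengths $|z|$ and balls $B(z,\rho)$ are Euclidean. On $r\ge r_1>2$ the metric and its inverse are bounded, and $r|g-\eta|+r^2|\partial g|\lesssim1$.

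The function $f$ is continuous, $F(u)=\int_0^uf$, and
\begin{gather}
0\le\tfrac52F(u)\le uf(u)\le6F(u),\label{F1}\\
|f(u)|\le|u|+|u|^5.\label{F2}
\end{gather}
These hold for $|u|^{p-1}u$ with $\frac32\le p\le5$. A positive coupling constant can be removed by rescaling $\phi$.

\begin{definition}
A finite energy solution is a real solution of (\ref{nlw}) with $(\phi,\phi_t)\in C(\R;H^1_{loc}\times L^2_{loc})$ and $\phi\in L^5_{t,loc}L^{10}_{loc}$, such that $\phi(0)/r\in L^2(r\ge4)$ and
\[
E=\int\Big(\tfrac12\big(\phi_t^2+\phi_x^2+\mu|\ang\phi|^2\big)+\mu F(\phi)\Big)dm<\infty\quad\text{at }t=0.
\]
\end{definition}

Let $T=d\phi\otimes d\phi-g\big(\frac12g(\nabla\phi,\nabla\phi)+F\big)$. For a vector field $X$ and a function $w$, the current $J=T(X,\cdot)+w\phi\,d\phi-\frac12\phi^2dw$ satisfies
\begin{equation}\label{div}
\operatorname{div}J=\nabla X(\nabla\phi,\nabla\phi)+(w-\tfrac12\operatorname{div}X)\,g(\nabla\phi,\nabla\phi)+w\phi f-F\operatorname{div}X-\tfrac12\phi^2\Box_gw .
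\end{equation}
Since $f(\phi)\in L^1_{loc}L^2_{loc}$, the integrated forms of (\ref{div}) follow by approximating $\phi$ with smooth solutions of the inhomogeneous linear equation. In particular $E$ is conserved. The flux of a vector $U$ through a spacelike surface $S$ is $\int_ST(U,n)\,d\sigma$.

Until theorem \ref{main} we divide $\phi$ by $E^{1/2}$, so that \emph{the energy is $1$}. This preserves (\ref{F1}), and (\ref{F2}) becomes
\begin{equation}\label{Theta}
|f(u)|\le\Theta(|u|+|u|^5),\qquad\Theta=1+E^2 .
\end{equation}
Implicit constants may depend on fixed cut-offs and exponents, but never on $\phi$, $f$ or $\Theta$.

In any affine co-ordinates we use the flat densities
\[
e=\tfrac12(\phi_t^2+|\nabla_y\phi|^2)+F,\qquad P=-\phi_t\nabla_y\phi .
\]
They satisfy $e-v\cdot P\ge0$ for $|v|\le1$. By the Hardy and Sobolev inequalities, at each time
\begin{equation}\label{basic}
\int\frac{\phi^2}{1+x^2}\,dm+\int_{r\ge r_1}e\,dy+\|\phi\|^2_{L^6(r\ge r_1)}\lesssim1 .
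\end{equation}

\begin{definition}
For a dyadic cube $Q=I\times Q_0\subset\R\times\R^3$ of side $\lambda$, let
\[
\alpha(\phi,Q)=\sup_{t\in I}\lambda^{-5/2}\int_{Q_0}|\phi(t)|\,dy .
\]
For $0<\eps\le1$, we call $Q$ an $\eps$-cube if $\alpha(\phi,Q)>\eps$.
\end{definition}

\begin{lemma}\label{cube}
If $Q\subset\{r\ge r_1\}$ is an $\eps$-cube, then $\|\phi(t)\|_{L^6(Q_0)}>\eps$ for some $t\in I$, and $\int_Q\phi^2dz\gtrsim\eps^3\lambda^3$.
\end{lemma}
\begin{proof}
The first claim is H\"older's inequality. By (\ref{basic}), $\lambda^{-5/2}\int_{Q_0}|\phi|$ has time derivative $O(1/\lambda)$. It therefore exceeds $\eps/2$ on a subinterval of length $c\eps\lambda$. On that subinterval $\int_{Q_0}\phi^2\ge\eps^2\lambda^2/4$.
\end{proof}

\section{The Morawetz type estimate}\label{sM}

Estimates (\ref{ld}) and (\ref{ile}) below are essentially those of \cite{MMTT,MWY1}. We prove them because we need them for all $f$ obeying (\ref{F1}), together with the refinement (\ref{far}). The device of prescribing $w$ first, constant inside $r=4$, is taken from Stogin \cite{St}.

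Given $h(x)$, let $w=\frac12r^{-2}(r^2h)_x$ and $N(t)=-\int\phi_t(h\phi_x+w\phi)\,dm$. Integration by parts gives
\begin{equation}\label{radial}
\frac{dN}{dt}=\int\Big[h_x\phi_x^2+\frac{\mu h(r-3)}{r^2}|\ang\phi|^2-\frac{(r^2w_x)_x}{2r^2}\phi^2+\mu\Big(w(\phi f-2F)-\frac{2hF}{r^2}\Big)\Big]dm .
\end{equation}
Fix $r_1\in(2,\frac52)$. For $R\ge10$ define
\begin{align*}
\cM(t)&=\int_{r\ge r_1}\Big[\frac{\phi_x^2}{r^2}+\frac{\phi^2}{r^4}+\frac Fr+\Big(1-\frac3r\Big)^2\Big(\frac{\phi_t^2}{r^2}+\frac{|\ang\phi|^2}{r}\Big)\Big]dy,\\
\cB_R(t)&=\int_{r\ge5}\Big[\frac{R\,\phi_x^2}{(r+R)^2}+\frac{R\,\phi^2}{r(r+R)^3}\Big]dm .
\end{align*}

\begin{theorem}\label{mor}
For $\beta>\frac32$, $R\ge10$, $K\ge1$ and $t_0\in\R$,
\begin{gather}
\iint\Big(\frac{\phi^2}{(1+x^2)^{\beta}}+\frac{\mu F}{r}\Big)dm\,dt\lesssim1,\label{ld}\\
\int\cM\,dt\lesssim1,\label{ile}\\
\int_{|t-t_0|\le KR}\cB_R\,dt\lesssim K^{-1/2}+\int_{|t-t_0|\le2KR}\cM\,dt.\label{far}
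\end{gather}
\end{theorem}
\begin{proof}
We may assume $\beta\le2$. Let $\nu=2\beta-2\in(1,2]$. Let $x_1$ correspond to $r=\sqrt5$, and put $\xi=L+x_1-x$ with $L$ large. Take
\[
w=(L/\xi)^{\nu}\ \ (r\le\sqrt5),\qquad w=1\ \ (\sqrt5\le r\le4),\qquad w=8\mu/r\ \ (r\ge4),
\]
and $h=2r^{-2}\int_0^xwr^2dx$. Then $h$ is bounded and has the sign of $r-3$, and $|N|\lesssim1$ by (\ref{basic}).

For $x\le0$ we have $h_x=2w-2\mu h/r\ge2w$, and the last term in (\ref{radial}) is $\gtrsim\mu F$.

For $3<r\le4$ we have $r^2h=2\int_3^r\frac{\rho^3d\rho}{\rho-2}<64(r-3)$. Hence $h_x>0$ and $2h/r^2<\frac12$ there.

For $r\ge4$ we have $h=8-A/r^2$ with $A>64$. Hence $h_x=2\mu A/r^3$ and
\[
\frac{2h}{r^2w}<\frac{2(r^2-8)}{r^2(r-2)}\le\frac12 .
\]
The last inequality is $(r-4)^2(r+2)\ge0$. The ratio tends to $0$ at infinity, so its supremum over $r\ge3$ is less than $\frac12$. By (\ref{F1}), the last term in (\ref{radial}) is $\gtrsim\mu F/r$ everywhere.

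The coefficient of $\phi^2$ vanishes for $\sqrt5<r<4$ and equals $4\mu(6r-16)/r^5$ for $r>4$. On $x\le x_1$, including the jump of $w_x$, that term contributes $\int w_x\phi\phi_x\,dm$. Let $I_0^2=\int w\xi^{-2}\phi^2$ and $I_1^2=\int w\phi_x^2$, both over $x\le x_1$ with measure $dx\,d\omega$. Integrating $\xi^{-\nu-2}\phi^2$ by parts gives
\[
I_0\le\tfrac2{1+\nu}I_1+L^{-1/2}\|\phi(x_1)\|_{L^2(S^2)} .
\]
Since $4\le r^2\le5$ there,
\[
\int_{x\le x_1}(h_x\phi_x^2+w_x\phi\phi_x)\,dm\ge8I_1^2-5\nu I_0I_1\ge I_1^2-CL^{-1}\|\phi(x_1)\|^2_{L^2(S^2)}.
\]
The trace of $\phi$ at $x_1$ is controlled by the terms already found on $\sqrt5\le r\le5$, which do not depend on $L$. So for large $L$ it is absorbed.

Integrating in time proves (\ref{ld}), except for the $\phi^2$ term at large $r$. It also proves $\int\cM_0\,dt\lesssim1$, where $\cM_0$ is $\cM$ with $\phi_x^2/r^3$ in place of $\phi_x^2/r^2$ and without $\phi_t^2$.

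Next take $h=-\chi R/(r+R)$, where $\chi=0$ for $r\le5$ and $\chi=1$ for $r\ge6$. Call the resulting functional $N_R$. For $r\ge6$ we have $w=\mu w_0$, where
\[
w_0=\frac1{r+R}+\frac R{2(r+R)^2}-\frac1r,\qquad-\Delta_yw_0=\frac{R(r+4R)}{r(r+R)^4}.
\]
The factors of $\mu$ change the coefficient of $\phi^2$ by $O(r^{-4})$, uniformly in $R$. The angular and nonlinear terms are $O(\cM_0)$. Thus
\begin{equation}\label{NR}
\cB_R\le C\,dN_R/dt+C\cM_0,\qquad|N_R|\lesssim1,
\end{equation}
and so $\int\cB_R\,dt\lesssim1$ uniformly in $R$. Multiplying by $R^{3-2\beta}$ and summing over dyadic $R$ completes (\ref{ld}). The case $R=10$ bounds $\phi_x^2/r^2$. Identity (\ref{div}) with $X=0$ and $w=(1-3/r)^2r^{-2}$, cut off near the horizon, then bounds the $\phi_t^2$ term. This gives (\ref{ile}).

Finally, Hardy's inequality gives $\int_{5\le r\le R}r^{-2}\phi^2dm\lesssim R\cB_R$. The Schwarz inequality then gives $|N_R|^2\lesssim R\cB_R$. Integrate (\ref{NR}) over $|t-t_0|\le\tau$ and average over $\tau\in[KR,2KR]$. The averaged boundary terms are $\lesssim(K^{-1}\int\cB_R\,dt)^{1/2}\lesssim K^{-1/2}$, which proves (\ref{far}).
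\end{proof}

\section{The Morawetz estimate about a point}\label{sC}

We now show that, on most dyadic scales about a given point, the solution is close to a flow along null rays through that point. The multiplier is an average of the flat Morawetz multipliers of slowly moving observers. Put $v(z)=2ty/|z|^2$, so that $|v|\le1$.

\begin{lemma}\label{centre}
Let $\phi$ solve (\ref{nlw}), with (\ref{F1}), for any smooth Lorentzian metric $g$ on an open set of $\R^4$ such that $g$ and $g^{-1}$ are bounded. Let $\zeta$ be a cut-off with values in $[0,1]$, compactly supported away from $z=0$. Suppose that $|z|^{-1}|g-\eta|+|\partial g|+|\partial\zeta|\le k(z)$ on its support. Then
\begin{multline}\label{onec}
\int\zeta^2\Big(\frac{e-v\cdot P}{|z|}+\frac{\phi^2}{|z|^3}\Big)dz\lesssim\int_{t=0}\frac{\zeta^2\phi^2}{|y|^2}\,dy\\
+\int_{\operatorname{supp}\zeta}\Big[ke+\Big(\frac k{|z|^2}+\frac{k^2+|\partial^2\zeta|}{|z|}\Big)\phi^2\Big]dz .
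\end{multline}
\end{lemma}
\begin{proof}
Let $\Omega_{\alpha\beta}$ be the generators of the Lorentz group and $S=t\partial_t+y\cdot\nabla_y$. Then
\[
2|z|^2(e-v\cdot P)=(S\phi)^2+\sum_{\alpha<\beta}(\Omega_{\alpha\beta}\phi)^2+2|z|^2F .
\]
We bound these terms and $\phi^2$ in three steps.

For $U=(1,\xi)/\sqrt{1-|\xi|^2}$, let $a_U=(\eta(z,z)+\eta(z,U)^2)^{1/2}$. This is the radius in the rest frame of $U$. It is convex and $\Box_\eta a_U=2/a_U$. Off the line $\R U$, its Hessian has kernel spanned by $z$ and $U$.

Let $a=\int a_U\varrho(\xi)\,d\xi$, where $\varrho$ is smooth, positive for $|\xi|<\frac12$, and zero elsewhere. Then $a$ is homogeneous of degree one. It is smooth for $z\ne0$: for $t\neq 0$ this is seen by substituting $\xi'=y/t-\xi$, and for $|y|>|t|/2$ it is clear. Its Hessian has kernel exactly $\R z$. Also $\Box_\eta a\gtrsim1/|z|$ and
\[
-\Box_\eta^2a=8\pi|t|^{-3}\varrho(y/t)\sqrt{1-|y/t|^2}\ge0 .
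\]
For $g=\eta$, $X=\nabla a$ and $w=\frac12\Box_\eta a$, the right side of (\ref{div}) is
\begin{multline*}
D^2a(\nabla\phi,\nabla\phi)+\tfrac12(\Box_\eta a)(\phi f-2F)-\tfrac14\phi^2\Box_\eta^2a\\
\gtrsim|z|^{-3}\Big(\sum(\Omega_{\alpha\beta}\phi)^2+|z|^2F+1_{|y|\le|t|/4}\,\phi^2\Big).
\end{multline*}
Use $\zeta^2X$ and $\zeta^2w$ with the metric $g$, and integrate. Since $X$ and $w$ are homogeneous of degrees $0$ and $-1$, the terms produced by $g-\eta$, $\partial g$ and derivatives of $\zeta$ are bounded by the last integral in (\ref{onec}).

To bound $\phi^2$ on $|y|\ge|t|/4$, write $r=|y|$ and $Z=t\partial_r+r\partial_t$. On the quadrant $t,r>0$, the field $Z/(t+r)$ has divergence $-1/(t+r)$. So, for compactly supported $u$ vanishing near $r=0$,
\[
\iint\frac{u^2}{t+r}\,dt\,dr\le4\iint\frac{(Zu)^2}{t+r}\,dt\,dr+2\int u(0,r)^2dr .
\]
Apply this to $u=\zeta\chi(r/t)\phi$, where $\chi$ rises from $0$ at $\frac18$ to $1$ at $\frac14$, and integrate in $\omega$. On the support of $u$ we have $dt\,dr\,d\omega/(t+r)\approx|z|^{-3}dz$. The field $Z$ is a bounded combination of the $\Omega_{\alpha\beta}$, and $Z\chi$ is bounded and supported in $r\le t/4$. So the right side is already controlled. The half $t<0$ is the same.

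Lagrange's identity gives
\[
(S\phi)^2\le\eta(z,z)\,\eta(\nabla\phi,\nabla\phi)+C\sum(\Omega_{\alpha\beta}\phi)^2 .
\]
Identity (\ref{div}) with $X=0$ and $w=\zeta^2\eta(z,z)|z|^{-3}$ bounds $\int w\,\eta(\nabla\phi,\nabla\phi)$ by $\int\zeta^2(F/|z|+\phi^2/|z|^3)$ and the same errors.
\end{proof}

\begin{theorem}\label{farcentre}
On the Schwarzschild manifold, with $z=(t-t_0,y)$ for any $t_0$,
\[
\int_{r\ge6}\Big(\frac{e-v\cdot P}{|z|}+\frac{\phi^2}{|z|^3}\Big)dz\lesssim1 .
\]
\end{theorem}
\begin{proof}
Cut off to $r\ge5$ and $|z|\le2\tau$, so that $k=Cr^{-2}+C\tau^{-1}1_{\tau\le|z|\le2\tau}$. The right side of (\ref{onec}) is bounded uniformly in $\tau$, by (\ref{ile}) and (\ref{basic}). Let $\tau\to\infty$.
\end{proof}

\section{Change of frame}\label{sF}

This section is local. We introduce small regions, each with its own scale and Lorentz frame, and give two ways to find a smaller region which carries less energy.

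Several absolute constants appear. The constant $C_0$ is fixed first, in lemma \ref{frame}. Then $\kappa,\Lambda,c_0$ are fixed in lemma \ref{refocus}, and finally $\delta\ll\kappa$.

\begin{definition}
A patch is an affine chart $z=z_1+\ell A\tilde z$, $|\tilde z|<2$, in which $\tilde g=\ell^{-2}g$ satisfies
\[
\tilde g(0)=\eta,\qquad|\tilde g-\eta|+|\partial\tilde g|\le\delta .
\]
Its core is $|\tilde z|\le c_0$, and its distortion is $D=\|A\|+\|A^{-1}\|$. Put $\tilde\phi=\ell^{1/2}\phi$. The patch has size $\cE$ if, on the disc $\{\tilde t=0,\ |\tilde y|<1\}$, the flux of $\partial_{\tilde t}$ is at most $\cE$ and $\int\tilde\phi^2d\tilde y\le C_0\cE$.
\end{definition}

The function $\tilde\phi$ solves (\ref{nlw}) for $\tilde g$ with nonlinearity $\ell^{5/2}f(\ell^{-1/2}u)$, which again obeys (\ref{F1}). Fluxes, and $L^6$ norms with respect to the induced volume of a hypersurface, are unchanged by the rescaling. All our patches lie in $r\ge r_1$, so $|\det A|\approx1$. Inside a patch we drop the tildes.

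\begin{lemma}\label{patch}
In a patch of size $\cE$ the following hold.
\begin{enumerate}
\item[(a)] $\int_{|y|<1/2}e\,dy\le(1+C\delta)\cE$ for $|t|\le\frac14$.
\item[(b)] If $H$ is a spacelike hyperplane, the flux of $\partial_t$ and $\|\phi\|_{L^6}^2$ on $H\cap\{|z|<\frac14\}$ are $\lesssim\cE$.
\item[(c)] If the core contains an $\eps$-cube, then $\cE\gtrsim\eps^2$, whatever the distortion.
\end{enumerate}
\end{lemma}
\begin{proof}
The energy identity on the cone $|y|+2|t|<1$ gives (a) and bounds the flux through the part of $H$ in the cone. Integrating $\phi_t$ gives $\|\phi\|^2_{H^1(|z|<2/5)}\lesssim\cE$, so the trace of $\phi$ on $H\cap\{|z|<\frac13\}$ is bounded in $L^2$.

The flux controls all derivatives tangent to $H$, however close $H$ is to being null. Indeed, in an orthonormal frame where $H$ has slope $\xi$, its density is
\[
\tfrac12|\nabla\phi+\xi\phi_t|^2+\tfrac12(1-|\xi|^2)\phi_t^2+F .
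\]
Sobolev's inequality gives (b) for Euclidean surface measure, which dominates the induced volume up to a constant. For (c), take for $H$ the level set of Schwarzschild time given by lemma \ref{cube}.
\end{proof}

In the next two lemmas we work on a ball, in affine co-ordinates for which $|g-\eta|$ is small. Distortion is measured relative to these co-ordinates. We assume that
\begin{equation}\label{H}
\int e\,dy+\|\phi\|_{L^6}^2\lesssim\cE\quad\text{on each time slice of the ball.}
\end{equation}

\begin{lemma}\label{frame}
Assume (\ref{H}) on $B(z_1,\rho)$, and let $\sigma=\rho\sup|\partial g|$. Let $U$ be future directed, with $g_{z_1}(U,U)=-1$ and $\gamma=|U|$, and suppose $\gamma^2\sigma$ is small. Let $\Sigma=\{t=t',\ |y-y_1|<\rho/2\}$ with $|t'-t_1|\le\rho/10$. Suppose
\[
(\text{flux of $U$ through $\Sigma$})+C\gamma\sigma\cE\le\cE'\le\cE .
\]
Then the ball contains a patch centred at $z_1$, of size $\cE'$ and distortion $\lesssim\gamma$, whose core contains $B(z_1,c\rho\gamma^{-7}\cE'/\cE)$.
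\end{lemma}
\begin{proof}
Let $A$ be a $g_{z_1}$-orthonormal frame with time vector $U$, so $\|A\|+\|A^{-1}\|\lesssim\gamma$. With $\ell_1=c\rho\gamma^{-3}$ and $c$ small, this defines a patch inside $B(z_1,\rho/10)$. Call the rescaled solution $\phi_1$.

Since $\gamma^2\sigma$ is small, the constant vector $U$ is timelike throughout the ball, and the hyperplane $H=\{\tilde t=0\}$ is spacelike there. The current $T(U,\cdot)$ has divergence $O(\gamma|\partial g|e)$. Apply the divergence theorem to the regions between $\Sigma$ and $H$ in the double cone $|y-y_1|+2|t-t'|<\rho/2$. The lateral fluxes have a favourable sign. So the flux through the unit disc of the patch is at most $\cE'$, and $\|\nabla\phi_1(0)\|^2_{L^2}\le3\cE'$ on that disc.

The patch lies in a ball of radius $C\gamma\ell_1$. Hence (\ref{H}) gives $\|\phi_1\|^2_{H^1(|\tilde z|<2)}\lesssim\gamma^3\cE$. By the trace inequality, $\|\phi_1(0)\|^2_{L^2}\lesssim\gamma^3\cE$ on the unit disc. Splitting $\phi_1(0)$ into its mean and a remainder in $L^6$ gives, for $\theta\le1$,
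\[
\theta^{-2}\int_{|\tilde y|<\theta}\phi_1(0)^2\le C_1\big(\|\nabla\phi_1(0)\|_{L^2}^2+\theta\|\phi_1(0)\|_{L^2}^2\big),
\]
with $C_1$ absolute. For $\theta=c\gamma^{-3}\cE'/\cE$ the right side is at most $4C_1\cE'$. We set $C_0=4C_1$ and take the patch with $\ell=\theta\ell_1$.
\end{proof}

The first application is to a solution whose energy moves almost entirely along one null direction.

\begin{lemma}\label{beam}
Assume (\ref{H}) on $B(z_1,R)$. Let $v$ be any function there with $|v|\le1$ and $|\partial v|\lesssim1/R$. Suppose that, for a small $\vartheta$,
\[
|g-\eta|+R|\partial g|\le\vartheta,\qquad R^{-1}\int_{B(z_1,R)}(e-v\cdot P)\,dz\le\vartheta^2\cE .
\]
Then there is a patch centred at $z_1$, of size $C\vartheta^{1/2}\cE$ and distortion $\lesssim\vartheta^{-1/2}$, whose core contains $B(z_1,c\vartheta^5R)$.
\end{lemma}
\begin{proof}
Let $\rho=\vartheta R$ and $v_1=v(z_1)$. On $B(z_1,\rho)$ we have $e-v_1\cdot P\le e-v\cdot P+C\vartheta e$. Averaging in time gives a disc $\Sigma$ as in lemma \ref{frame} with $\int_\Sigma(e-v_1\cdot P)\lesssim\vartheta\cE$.

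Take $U$ parallel to $(1,(1-C'\vartheta)v_1)$, with $C'$ large. Then $\gamma\lesssim\vartheta^{-1/2}$ and $\sigma\le\vartheta^2$. The flux density of $U$ is $\lesssim\gamma(e-v_1\cdot P+\vartheta e)$. Lemma \ref{frame} applies with $\cE'=C\vartheta^{1/2}\cE$.
\end{proof}

The second application gains only a fixed factor, and it fails only for the following discs.

\begin{definition}
In a patch of size $\cE$, let $\Sigma(z,\rho)=\{t\}\times B(y,\rho)$, where $z=(t,y)$ is in the core and $\rho\le c_0/4\Lambda$. This disc is heavy if
\[
\int_\Sigma e\,dy\ge(1-\kappa)\cE\qquad\text{and}\qquad\Big|\int_\Sigma P\,dy\Big|\le\kappa^{1/2}\cE .
\]
\end{definition}

\begin{lemma}\label{light}
If $\Sigma(z,\rho)$ is not heavy, there is a patch centred at $z$, of size $(1-\kappa/4)\cE$ and relative distortion $\lesssim1$, whose core contains $B(z,c\rho)$.
\end{lemma}
\begin{proof}
If the first condition fails, take $U$ parallel to $\partial_t$. If the second fails, take $U$ of speed $\kappa^{1/2}$ in the direction of $\int_\Sigma P$. By lemma \ref{patch}(a), the flux is then at most
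\[
\Big(\frac{1-\kappa}{\sqrt{1-\kappa}}+C\delta\Big)\cE .
\]
In both cases lemma \ref{frame} applies on $B(z,2\rho)$, since $\delta\ll\kappa$.
\end{proof}

A virial argument shows that once nearly all the energy has been at rest in a small disc, this cannot happen again far away.

\begin{lemma}\label{refocus}
If $\kappa$, $c_0$, $\delta$ and $\Lambda^{-1}$ are small enough, then any two heavy discs $\Sigma(z_0,\rho_0)$ and $\Sigma(z_1,\rho_1)$ satisfy $|z_1-z_0|\le\Lambda\max(\rho_0,\rho_1)$.
\end{lemma}
\begin{proof}
Let $\rho=\max(\rho_0,\rho_1)$ and $d=|z_1-z_0|\le2c_0$, and suppose $d>\Lambda\rho$. We write $o(1)$ for quantities which tend to zero with the four parameters.

For $|t|\le c_0$, the energy identity shows that $B(y_i,\rho+2|t-t_i|)$ contains energy $(1-o(1))\cE$. By lemma \ref{patch}(a), the rest of $|y|<\frac12$ contains $o(1)\cE$. So the second disc meets $B(y_0,\rho+2|t_1-t_0|)$, which forces $|t_1-t_0|\ge d/4$.

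Integrating $\phi$ radially inwards from $|y-y_i|=\frac18$ gives, for $a<b\le\frac1{16}$,
\[
\int_{a\le|y-y_i|\le b}\phi^2\lesssim b^2\int_{a\le|y-y_i|\le1/8}|\nabla\phi|^2+b^3\cE .
\]
Also $\int_{|y-y_i|\le\rho}\phi^2\lesssim\rho^2\cE$, by lemma \ref{patch}(b). Hence $\int\phi^2=o(1)d^2\cE$ over $|y-y_0|\le4d$ at the times $t_0$ and $t_1$. The same bound holds over $3d\le|y-y_0|\le4d$ at all times between them.

Let $\zeta(y)$ equal $1$ for $|y-y_0|\le3d$ and vanish for $|y-y_0|\ge4d$. Integrate (\ref{div}) between $t_0$ and $t_1$, with $X=\zeta\,(y-y_0)\cdot\nabla_y$ and $w=\frac75\zeta$. Where $\zeta=1$, its flat part is
\[
\tfrac1{10}\phi_t^2+\tfrac9{10}|\nabla_y\phi|^2+\tfrac75\phi f-3F\ge\tfrac15e .
\]
The errors from the metric and the cut-off are $o(1)d\cE$. So the space-time integral is at least $(\frac1{20}-o(1))d\cE$.

Up to errors $o(1)d\cE$, the boundary term at $t_i$ is $(y_i-y_0)\cdot\int_{\Sigma(z_i,\rho_i)}P$. This is itself $o(1)d\cE$, because the discs are heavy. We have a contradiction.
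\end{proof}

\section{Induction on the local energy}\label{sI}

Our goal in this section is theorem \ref{local}, which counts the $\eps$-cubes in one patch. We subdivide about the smallest heavy disc. Lemma \ref{light} then applies on every scale, and lemma \ref{beam} on all but a bounded number of scales.

\begin{lemma}\label{subdiv}
There are absolute constants $q_1,C_2$ with the following property. Each patch $\Pi$, of size $\cE\lesssim1$ and distortion $D$, contains a finite family of patches $\Pi_j$, of sizes $\cE_j$ and distortions $D_j$, such that
\[
\sum_j\cE_j^{q_1}\le\tfrac12\cE^{q_1},\qquad D_j\le(\cE/\cE_j)^{C_2}D .
\]
All but $O((D/\eps)^{14})$ of the $\eps$-cubes in the core of $\Pi$ lie in the core of some $\Pi_j$.
\end{lemma}
\begin{proof}
We use the co-ordinates of $\Pi$.

\emph{Choice of centre.} The density $e$ is continuous in time with values in $L^1$. So, if there are heavy discs, their radii have a positive infimum. Choose a heavy $\Sigma(z_0,\rho_0)$ with $\rho_0$ at most twice this infimum, and put $R_0=8\Lambda\rho_0$. If there are none, put $z_0=0$ and $R_0=2c_0$.

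Let $R$ run over the numbers $2^kR_0<4c_0$, $k\ge0$. Let $G_R$ be the part of the core where $R/4\le|z-z_0|\le R$, omitting the lower bound when $R=R_0$. For $z\in G_R$, the disc $\Sigma(z,R/24\Lambda)$ is not heavy. For $R=R_0$ this follows from the choice of $\rho_0$, and for $R>R_0$ from lemma \ref{refocus}.

Let $z'$ be affine co-ordinates centred at $z_0$, with linear part $I+O(\delta)$, in which $g(z_0)=\eta$. Apply lemma \ref{centre} in these co-ordinates, cutting off to $\rho\le|z'|\le\frac15$. Then $k\lesssim1+\rho^{-1}1_{|z'|\le2\rho}$. By lemma \ref{patch}(b) and Hardy's inequality on time slices, the right side of (\ref{onec}) is $\lesssim\cE$ uniformly in $\rho$. Consequently the numbers
\[
b_R=R+\frac1\cE\int_{|z'|\le4R}\Big(\frac{e-v\cdot P}{R}+\frac{\phi^2}{R^3}\Big)dz'
\]
satisfy $\sum_Rb_R\lesssim1$.

\emph{Choice of patches.} Fix a small absolute $b_*$.

Suppose $R=R_0$ or $b_R\ge b_*$. There are $O(1)$ such $R$. At each point of $G_R$, lemma \ref{light} gives a patch of size $(1-\kappa/4)\cE$ whose core contains a ball of radius $cR$.

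For the other $R$, apply lemma \ref{beam} in the co-ordinates $z'$, on balls of radius $R/8$, with $\vartheta=b_R^{1/30}$. Its hypotheses hold because $|g-\eta|+R|\partial g|\lesssim R\le b_R$. At each point of $G_R$ we get a patch of size $b_R^{1/120}\cE$ and relative distortion $\lesssim b_R^{-1/60}$. Its core contains a ball of radius $cb_R^{1/6}R$.

In each case keep the patches centred on a maximal subset of $G_R$ separated by half that radius. There are $O(1)$ of them in the first case and $O(b_R^{-2/3})$ in the second. So
\[
\sum_j(\cE_j/\cE)^{q_1}\le C(1-\kappa/4)^{q_1}+C\sum_{b_R<b_*}b_R^{q_1/120-2/3}\le\tfrac12
\]
for large $q_1$. The bound on $D_j$ holds for large $C_2$.

\emph{The remaining cubes.} Let $Q$ be an $\eps$-cube of side $\lambda$ in the core, and put $\tilde\lambda=\lambda/\ell$. In our co-ordinates $Q$ has volume $\approx\tilde\lambda^4$ and diameter $\lesssim D\tilde\lambda$. Let $R$ be least with $Q\subset\{|z-z_0|\le R\}$.

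If the diameter of $Q$ is less than $c'b_R^{1/6}R$, then $Q\subset G_R$, and $Q$ lies in the core of some $\Pi_j$. Otherwise $\tilde\lambda\gtrsim b_R^{1/6}R/D$. By lemma \ref{cube},
\[
\eps^3\tilde\lambda^3\lesssim\int_Q\phi^2\lesssim b_RR^3,
\]
and so $b_R\gtrsim(\eps/D)^6$.

Dyadic cubes of equal side are disjoint. Comparing volumes and summing over $\lambda$, there are $\lesssim D^4b_R^{-2/3}$ remaining cubes for each $R$. The sum over those $R$ with $b_R\gtrsim(\eps/D)^6$ is $\lesssim D^4(D/\eps)^{10}\sum_Rb_R$.
\end{proof}

\begin{theorem}\label{local}
There is an absolute $N_1$ such that the core of a patch of size $\lesssim1$ and distortion $\lesssim1$ contains $O(\eps^{-N_1})$ $\eps$-cubes.
\end{theorem}
\begin{proof}
Iterate lemma \ref{subdiv} to produce a tree of patches. The sum of the $q_1$-th powers of the sizes is halved in each generation, so its total over the tree is $O(1)$.

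By lemma \ref{patch}(c), only patches of size $\gtrsim\eps^2$ can have an $\eps$-cube in their core. There are $O(\eps^{-2q_1})$ of these, and each has distortion $O(\eps^{-2C_2})$. Sizes tend to zero along every branch, so every $\eps$-cube is an exceptional cube for one of these patches. Each patch has $O(\eps^{-14(2C_2+1)})$ exceptional cubes.
\end{proof}

\section{The photon sphere}\label{sT}

At $r=3$, theorem \ref{mor} controls $\phi_x$ but not the other derivatives, and energy may stay there for a long time. We show that a concentration there nevertheless costs a definite amount of $\iint(\phi_x^2+\phi^2)$. This is the only place where the constant $\Theta$ of (\ref{Theta}) is used.

In this section norms refer to $dx\,d\omega$. The function $\psi=r\phi$ satisfies
\[
\psi_{tt}+H\psi=\psi-\mu rf(\phi),\qquad H=-\partial_x^2+V,\qquad V=-\mu r^{-2}\Delta_{S^2}+2\mu r^{-3}+1 .
\]
We use the local Strichartz estimates for smooth coefficients \cite{MSS,MMTT}. If $u_{tt}+Hu=G$, with data and source supported in a fixed bounded range of $x$, then on $|t-t_1|\le1$
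\begin{equation}\label{str}
\|u\|_{L^\infty L^6\cap L^5L^{10}\cap L^4L^{12}}\lesssim\|(u,u_t)(t_1)\|_{H^1\times L^2}+\|G\|_{L^1L^2}.
\end{equation}
By finite speed of propagation, (\ref{str}) can be restricted to domains of dependence.

\begin{theorem}\label{trap}
There are $O(\Theta^{38}\eps^{-18})$ integers $k$ such that $\|\phi(t)\|_{L^6(|r-3|\le1/2)}>\eps$ for some $t\in[k,k+1]$.
\end{theorem}
\begin{proof}
Let $u=\chi(x)\psi$, where $\chi$ has compact support and equals $1$ on a neighbourhood of $|r-3|\le\frac12$. Then $u_{tt}+Hu=G$, with $\|G(t)\|_{L^{6/5}}\lesssim\Theta$. Put
\[
b_k=\int_{k-1}^{k+2}\|u_x\|_{L^2}^2dt,\qquad Y[u]^2=\|u_x\|_{L^2}^2+\|H^{-1/2}u_{xt}\|_{L^2}^2 .
\]
By (\ref{ile}), $\sum_kb_k\lesssim1$. Also $Y[u]\lesssim1$.

We have $(u_x)_{tt}+Hu_x=G_x-V'u$. Pair this with $\zeta(t)^2H^{-1}u_x$, where $\zeta=1$ on $[k,k+1]$ and $\zeta$ is supported in $[k-1,k+2]$. This gives
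\[
\int\zeta^2\|H^{-1/2}u_{xt}\|^2=\int\zeta^2\|u_x\|^2-\int2\zeta\zeta'\langle H^{-1}u_x,u_{xt}\rangle-\int\zeta^2\langle G_x-V'u,H^{-1}u_x\rangle .
\]
By local elliptic regularity, $\partial_xH^{-1}$ maps $L^2$ to $L^6_{loc}$. Also $\|H^{-1/2}V'u\|_{L^2}\lesssim\|u\|_{H^1}$. So each integrand on the right is $O(\Theta\|u_x\|_{L^2})$, and
\[
\int_k^{k+1}Y[u]^2dt\lesssim\Theta b_k^{1/2}.
\]

Let $\tau=c\eps^3\Theta^{-6}$, with $c$ small. All but $O(\Theta^2\tau^{-6})=O(\Theta^{38}\eps^{-18})$ integers $k$ have $b_k\le\tau^6\Theta^{-2}$. Fix one that does. Every subinterval of $[k,k+1]$ of length $\tau$ contains a time $t_1$ with $Y[u](t_1)\lesssim\tau$.

Let $u_0$ solve $\partial_t^2u_0+Hu_0=0$ with the same data as $u$ at $t_1$. The equation for $\partial_xu_0$ gives
\[
\big|\tfrac d{dt}Y[u_0]\big|\le\|H^{-1/2}V'u_0\|_{L^2}\lesssim1 .
\]
So $\|\partial_xu_0\|_{L^2}\lesssim\tau$ for $|t-t_1|\le\tau$. We now use the product form of Sobolev's inequality, $\|u\|_{L^6}^3\lesssim\prod_i\|\partial_iu\|_{L^2}$, with a partition of unity on $S^2$. On this time interval it gives
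\[
\|u_0\|_{L^\infty L^6}\lesssim\tau^{1/3},\qquad\|u_0\|^5_{L^5L^{10}}\le\|u_0\|_{L^\infty L^6}\|u_0\|^4_{L^4L^{12}}\lesssim\tau^{1/3}.
\]

Consider the domain of dependence of $\{t_1\}\times\{\chi=1\}$, with $|t-t_1|\le\tau$. It contains $|r-3|\le\frac12$ at these times. Let $\mathcal X$ be the $L^5L^{10}$ norm of $\psi$ on it. Applying (\ref{str}) to $\psi-u_0$ gives
\[
\mathcal X\lesssim\tau^{1/15}+\Theta\tau+\Theta\mathcal X^5 .
\]
The same holds on shorter intervals. Since $\Theta\tau^{4/15}$ is small, continuity gives $\mathcal X\lesssim\tau^{1/15}$. A second use of (\ref{str}) gives $\|\psi\|_{L^\infty L^6}\lesssim\Theta\tau^{1/3}\le c^{1/3}\eps$ on the domain. For small $c$, the integer $k$ is therefore not one of those being counted.
\end{proof}

\section{Global Decay}\label{sG}

We begin by counting concentration cubes on the whole manifold. The global estimate then follows from a pointwise inequality of Hedberg type \cite{He}.

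Let $\chi(r)$ be smooth, with values in $[0,1]$, zero near $r=2$ and equal to $1$ for large $r$. We regard $\chi\phi$ as a function on $\R\times\R^3$. Put $\Theta_\chi=1$ if $\chi$ vanishes near $r=3$, and $\Theta_\chi=\Theta^{38}$ otherwise.

\begin{lemma}\label{count}
There is an absolute $N$ such that, for $0<\eps\le1$, the number of dyadic cubes with $\alpha(\chi\phi,Q)>\eps$ is $O(\Theta_\chi\eps^{-N})$.
\end{lemma}
\begin{proof}
At each point near $\R\times\operatorname{supp}\chi$ there is a patch with time axis parallel to $\partial_t$, scale $\ell=cr$ and distortion $\lesssim1$. Its size is $\lesssim1$, by (\ref{basic}).

Cover $\R\times\operatorname{supp}\chi$ by disjoint dyadic cubes $W$ of side $\approx c'r$, with $c'\ll c$. Then $W$ lies in the core of each such patch centred in its double. Let $W^*$ be a ball of radius $\approx cr$ containing these patches. We take $c$ so small that the $W^*$ lie in some $\{r\ge r_1\}$ and have bounded overlap. If $\chi$ vanishes near $r=3$, we also require them to stay a fixed distance from $r=3$. Write $R$ for the value of $r$ at the centre of $W$.

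\emph{Reduction to cubes inside some $W$.} Suppose $\alpha(\chi\phi,Q)>\eps$. By the $L^6$ bound, the part of $Q_0$ where $r\le c\eps^{2/5}\lambda$ contributes at most $\eps/2$. Subdivide $Q$ into cubes of side $2^{-j}\lambda$, where $2^{-j}$ is a small multiple of $\eps^{2/5}$. One of these lies in some $W$ and is a $c\eps^{6/5}$-cube for $\phi$. It determines $Q$, which is its $j$-th dyadic ancestor.

It therefore suffices to count $\eps$-cubes contained in some $W$. By theorem \ref{local}, each $W$ contains $O(\eps^{-N_1})$ of them. Call $W$ \emph{active} if it contains at least one. It remains to count the active $W$.

An active $W$ satisfies
\begin{equation}\label{active}
R^{-1}\int_{W^*}(e+R^{-2}\phi^2)\,dz\gtrsim\eps^2 .
\end{equation}
Otherwise, averaging in time would give a patch of size $\ll\eps^2$ with $W$ in its core, contrary to lemma \ref{patch}(c).

\emph{Bounded distance.} Let $\vartheta=c\eps^4$ and $R_1=C/\vartheta$. If $\chi$ does not vanish near $r=3$, theorem \ref{trap} and lemma \ref{cube} show that $O(\Theta^{38}\eps^{-18})$ active cubes lie in $|r-3|\le\frac12$. For the other cubes with $R\le R_1$, the left side of (\ref{active}) sums to $O(R_1)$, by (\ref{ile}). So $O(R_1\eps^{-2})$ of them are active.

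\emph{Large distance.} Let $W$ be active, with $R>R_1$ and central time $t_W$. Identity (\ref{div}), with $X=0$ and $w$ a cut-off to the double of $W^*$, bounds the $\phi_t^2$ term in (\ref{active}) by the other terms on that double. Hence
\[
\eps^2\lesssim\int_{|t-t_W|\le R}(\cB_R+\cM)\,dt .
\]
By (\ref{far}) with $K=C\eps^{-4}$, the interval $|t-t_W|\le2KR$ has measure $\ge c\eps^2$ with respect to $\cM\,dt$. By (\ref{ile}), we can choose $O(\eps^{-2})$ times $t_j$ such that every interval of this measure contains one of them. Thus $|t_W-t_j|\le2KR$ for some $j$.

Fix $j$, and define $v$ with respect to the centre $(t_j,0)$. Let
\[
b(W)=R^{-1}\int_{W^*}(e-v\cdot P+R^{-2}\phi^2)\,dz .
\]
By theorem \ref{farcentre}, $\sum b(W)\lesssim K^3$, summed over the cubes with $R>R_1$ and $|t_W-t_j|\le2KR$.

We claim that $b(W)\gtrsim\eps^3\vartheta^{15}$ for each active one. This is clear unless $b(W)\le c\vartheta^2$. In that case lemma \ref{beam} applies at every point of $W$, since $|g-\eta|+R|\partial g|\lesssim1/R_1$. It gives patches of size $C\vartheta^{1/2}\ll\eps^2$, whose cores contain balls of radius $c\vartheta^5R$. By lemma \ref{patch}(c), none of these cores contains an $\eps$-cube. So an $\eps$-cube in $W$ has side $\lambda\gtrsim\vartheta^5R$, and lemma \ref{cube} gives
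\[
b(W)\ge R^{-3}\int_Q\phi^2\gtrsim\eps^3\vartheta^{15}.
\]
The number of active cubes with $R>R_1$ is therefore $O(\eps^{-5}K^3\vartheta^{-15})$, a fixed power of $1/\eps$.
\end{proof}

We now undo the normalisation of the energy.

\begin{theorem}\label{main}
There is an absolute $q_0<\infty$ with the following property. Let $f$ satisfy (\ref{F1}) and (\ref{F2}); for instance, let $f(u)=|u|^{p-1}u$ with $\frac32\le p\le5$. Let $r_0>2$, $d>0$, $q_0\le q<\infty$ and $\frac1q+\frac3s=\frac12$. Then every finite energy solution of (\ref{nlw}) satisfies
\begin{align}
\|\phi\|_{L^q_tL^s(\R\times\{r\ge r_0\})}&\le C_{q,r_0}\,E^{1/2}(1+E)^{76/q},\label{m1}\\
\|\phi\|_{L^q_tL^s(\R\times\{r\ge r_0,\ |r-3|\ge d\})}&\le C_{q,r_0,d}\,E^{1/2},\label{m2}
\end{align}
with constants independent of $f$ and $\phi$. Moreover
\begin{equation}\label{m3}
\lim_{t\to\pm\infty}\|\phi(t)\|_{L^6(r\ge r_0)}=0 .
\end{equation}
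\end{theorem}
\begin{proof}
Choose $\chi=1$ on the region in question, vanishing near $r=3$ in the case of (\ref{m2}). Let $u=E^{-1/2}\chi\phi$. By (\ref{basic}), $\|\nabla_yu(t)\|_{L^2}\lesssim1$ and $\alpha(u,Q)\lesssim1$.

Let $q_0=\frac32(N+3)$, and define $\sigma$ by $q=\frac3{2\sigma}-1$. Then $0<\sigma<\frac12$ and $1/\sigma\ge N+1$. Summing lemma \ref{count} over dyadic $\eps$ gives
\[
\sum_Q\alpha(u,Q)^{1/\sigma}\lesssim\Theta_\chi .
\]
Let $\mathcal A(t)=\sup\lambda^{-\sigma}\alpha(u,Q)$, over the cubes $Q=I\times Q_0$ with $t\in I$. Since $|I|=\lambda$,
\[
\int\mathcal A(t)^{1/\sigma}dt\le\sum_Q\alpha(u,Q)^{1/\sigma}\lesssim\Theta_\chi .
\]

Let $\mathsf M$ be the Hardy--Littlewood maximal operator on $\R^3$. Compare $u(t,y)$ with its mean over the dyadic cube of side $\lambda$ containing $y$. This gives
\[
|u|\lesssim\lambda\,\mathsf M(\nabla_yu)+\lambda^{\sigma-1/2}\mathcal A(t).
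\]
Optimising in $\lambda$,
\[
|u|\lesssim\mathsf M(\nabla_yu)^{\theta}\mathcal A^{1-\theta},\qquad\theta=\frac{1-2\sigma}{3-2\sigma}.
\]
Here $s\theta=2$ and $q(1-\theta)=1/\sigma$. The maximal theorem gives $\|u(t)\|_{L^s}^q\lesssim\mathcal A(t)^{1/\sigma}$. Integrating in time, and using $\Theta^{38}\le(1+E)^{76}$, proves (\ref{m1}) and (\ref{m2}).

For each $\eps$, only finitely many cubes have $\alpha(u,Q)>\eps$. So for large $|t|$, every cube with $t\in I$ has $\alpha(u,Q)\le\eps$. The same pointwise inequality with $\sigma=0$ then gives $\|u(t)\|_{L^6}\lesssim\eps^{2/3}$. This proves (\ref{m3}).
\end{proof}

\begin{remark}
For $p<5$, the usual subcritical theory gives a global solution for all data of finite energy. For $p=5$, theorem \ref{main} itself rules out blow-up. Apply it to the subcritical nonlinearities $f_n(u)=\min(u^4,n^2u^2)u$, which obey (\ref{F1}) and (\ref{F2}). On a compact domain of dependence, split time into a number of intervals, independent of $n$, on which the $L^qL^s$ norm of $\phi_n$ is small. Since $L^5L^{10}$ interpolates between $L^qL^s$ and $L^4L^{12}$, (\ref{str}) bounds $\phi_n$ in $L^5L^{10}$ uniformly in $n$. By (\ref{str}) again, $\phi_n$ converges in this norm to the local quintic solution on compact subintervals of its life span. That solution inherits the bound and therefore continues.
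\end{remark}

\begin{remark}
The restriction to $r\ge r_0$ cannot simply be dropped, since $E$ does not control the $L^6$ norm up to the horizon even at $t=0$. We have not tried to optimise $q_0$ or the exponent $76$. We do not know whether the factor $(1+E)^{76/q}$ is needed at the photon sphere.
\end{remark}

\end{document}
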